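# Bounded-window cutoff for the Swendsen–Wang dynamics throughout the high-temperature phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge1$, $q\ge2$ and $0<\beta<\beta_c(d,q)$, we prove that the Swendsen–Wang dynamics for the $q$-state Potts model on $(\mathbb Z/n\mathbb Z)^d$ has mixing time $\frac{d\log n}{2\log(1/(1-\gamma))}+O(1)$, where $\gamma$ is the infinite-volume spectral gap. Nam and Sly proved this for sufficiently small $\beta$, with error $O(\log\log n)$. They conjectured cutoff at all non-critical temperatures, and our result settles the high-temperature half of that conjecture.

## 1. Introduction

The Potts measure on $\mathbb T=(\mathbb Z/n\mathbb Z)^d$ is $\pi(\sigma)\propto\exp(\beta\,\#\{\text{monochromatic edges}\})$. A step of the Swendsen–Wang (SW) chain from $X_t$ opens each monochromatic edge independently with probability $1-e^{-\beta}$, producing an edge set $\omega_t$. It then gives each cluster of $\omega_t$ an independent uniform colour, producing $X_{t+1}$.

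Let $P$ be the transition operator and $\lambda_n$ its second eigenvalue. Set
$$\mathsf d_n(t)=\max_x\|P^t(x,\cdot)-\pi\|_{\rm TV},\qquad t_{\rm mix}(\varepsilon)=\min\{t:\mathsf d_n(t)\le\varepsilon\}.$$
Let $\beta_c$ be the critical inverse temperature on $\mathbb Z^d$, with $\beta_c=\infty$ for $d=1$. For $\beta<\beta_c$, let $\gamma$ be the spectral gap of the SW operator on $L^2$ of the infinite-volume Gibbs measure, and put
$$\lambda=1-\gamma,\qquad t_*=\frac{d\log n}{2\log(1/\lambda)}.$$

### Previous results

Nam and Sly [NS] proved $t_{\rm mix}(\varepsilon)=t_*+O(\log\log n)$ for sufficiently small $\beta$. To my knowledge this is the best cutoff result for SW on the lattice. For larger $\beta$ the following is known.

* Blanca, Caputo, Parisi, Sinclair and Vigoda [BCPSV] proved $O(\log n)$ mixing on cubes under strong spatial mixing. That hypothesis holds up to $\beta_c$ when $d=2$ or $q=2$, but is not known to do so in general.
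* For all $d,q$ and $\beta<\beta_c$, the results of Blanca, Gheissari, Park and Zhang [BGPZ] give relaxation time $n^{o(1)}$.

Bounded cutoff windows are known for other chains: Ising Glauber dynamics for all $\beta<\beta_c$ [LS2], Potts Glauber dynamics for small $\beta$ [SY], and low-temperature SW on the complete graph [BS].

### New results

**Theorem A.** *Let $d\ge1$, $q\ge2$ and $0<\beta<\beta_c(d,q)$. Then $0<\gamma<1$. There are $c,C>0$ such that, for all large $n$, we have $|\lambda_n-\lambda|\le Cn^{-c}$ and*
$$1-C\lambda^{2(t_*-t)}\le \mathsf d_n(t)\le C\lambda^{t-t_*}\qquad(t_*/2\le t\le 2t_*).$$
*In particular, $t_{\rm mix}(\varepsilon)=t_*+O_\varepsilon(1)$ for every $\varepsilon\in(0,1)$.*

This extends the theorem of [NS] to the whole high-temperature phase. The $O(1)$ window is new even for small $\beta$. We do not treat $\beta\ge\beta_c$.

For a subgraph $G$ of $\mathbb T$, the Edwards–Sokal measure is
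$$\nu_G(\sigma,\omega)\propto(e^\beta-1)^{|\omega|}\,\mathbf 1\{\sigma_u=\sigma_v\text{ for all }uv\in\omega\}.$$
We write $\nu_W$ when $G$ is induced by a vertex set $W$, and $\nu=\nu_{\mathbb T}$. Let $\operatorname{Ent}(F\mid\mathcal G)=\operatorname{Ent}F-\operatorname{Ent}\mathbb E[F\mid\mathcal G]$ denote averaged conditional entropy, and define $\operatorname{Var}(F\mid\mathcal G)$ likewise. Both decrease as $\mathcal G$ grows. Put
$$I(F)=\operatorname{Ent}(F\mid\sigma)+\operatorname{Ent}(F\mid\omega).$$

**Theorem B.** *For $0<\beta<\beta_c$ there is $K=K(d,q,\beta)$ such that $\operatorname{Ent}F\le K\,I(F)$ under $\nu_W$, for all large $n$, all $W\subset\mathbb T$ and all $F\ge0$.*

This is the spin/edge factorization introduced in [BCPSV], now without the strong spatial mixing hypothesis.

### Outline

The method of [NS] needs Bernoulli percolation with parameter $1-e^{-\beta}$ to be subcritical. Near $\beta_c$ this can fail, and a single step can create a giant cluster. We use Theorem B, in the equivalent form of hypercontractivity, to show that clusters have exponential tails after a bounded number of steps (§5).

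As in [LS1, NS], we then compare the chain with a product over distant boxes. An entropy inequality (§6) replaces the coalescing coupling used there. Finally, we show that the top of the spectrum consists of sums of almost local functions (§§7–8). This removes the logarithmic losses.

## 2. Preliminaries

Constants $c,C$ depend only on $d,q,\beta$, and $n$ is always large. Distances are $\ell^\infty$ distances. We write $A^{+r}$ for the $r$-neighbourhood of $A$, $B_r(v)=\{v\}^{+r}$, and $E(A)$ for the set of edges inside $A$.

Expectations and norms refer to equilibrium unless indicated otherwise, and $\|\cdot\|=\|\cdot\|_2$. A *density* is a nonnegative function of mean one. A function is *$A$-local* if it depends only on $\sigma_A$. Put
$$\Pi_Af=\mathbb E[f\mid\sigma_A],\qquad Tf=\mathbb E[f(\sigma)\mid\omega],\qquad T^*g=\mathbb E[g(\omega)\mid\sigma].$$
Then $P=T^*T$, so $0\le P\le1$.

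Let $\mathcal F_A$ be generated by $\sigma_A$ and $\omega_{E(A)}$. Let $\mathcal C_A$ be generated by the clusters meeting $A$, including their open edges and colours. We use the following standard facts [G].

* Given $\sigma$, the edges are independent, each with a law determined by the spins at its endpoints.
* Given the other edges, an edge is closed with probability at least $e^{-\beta}$.
* Each spin configuration on $A$ has probability at least $e^{-C|A|}$, and each atom of $\nu_W$ has mass at least $e^{-C|W|}$.
* Under $\nu_W$, given $\mathcal C_A$, the configuration on the set $W'$ of remaining vertices has law $\nu_{W'}$.

**Grids.** Let $\ell$ be a large integer with $L=\ell^4\le n$. Choose $Z\subset\mathbb Z/n\mathbb Z$ with consecutive gaps in $[L/2,L]$. For $1\le j\le s=\lfloor\ell^2/100\rfloor$, put $Z_j=Z+40j\ell^2$. These sets are at mutual distance at least $40\ell^2$.

Let $\Omega_j$ be the set of vertices all of whose coordinates are at distance more than $10\ell^2$ from $Z_j$. It is a union of boxes, called *rooms*, with sides at most $L-20\ell^2$ and mutual distances exceeding $20\ell^2$. Every edge lies in $E(\Omega_j)$ for all but at most $d$ indices $j$.

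### Two general lemmas

In this subsection $(\sigma,\omega)$ is any pair of finitely valued random variables whose joint atoms have mass at least $e^{-M}$, with $M\ge2$. Let $\rho$ be the norm of $T$ on centred functions. For $0<\delta\le1/2$, say that $\mathrm{SE}(\delta,\eta)$ holds if
$$\delta\operatorname{Ent}F\le I(F)+\eta\quad\text{for every density }F.$$

**Lemma 2.1.**

1. *With $p=2-\delta$, $\mathrm{SE}(\delta,\eta)$ holds if and only if $\mathbb E[f(\sigma)g(\omega)]\le e^{\eta/p}\|f\|_p\|g\|_p$ for all $f,g$.*
2. *$\mathrm{SE}(\delta,0)$ is preserved under independent products.*
3. *If $\rho<1$, then $\mathrm{SE}(c(1-\rho)/M,0)$ holds, with $c$ absolute.*

*Proof.* Part 1 is entropy duality [CC]. The inequality SE says
$$\operatorname{Ent}\mathbb E[F\mid\sigma]+\operatorname{Ent}\mathbb E[F\mid\omega]\le p\operatorname{Ent}F+\eta.$$
Both implications follow from $\log\mathbb Ee^U=\sup_F\{\mathbb E[FU]-\operatorname{Ent}F\}$. For the converse, take $f^p=\mathbb E[F\mid\sigma]$ and $g^p=\mathbb E[F\mid\omega]$.

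Thus $\mathrm{SE}(\delta,0)$ means $\|T\|_{p\to p'}\le1$, where $p'=p/(p-1)$. This tensorizes by Minkowski's inequality, giving part 2.

Part 3 is as in [DS]. From $x\log x-x+1\le C(1+\log^+x)(\sqrt x-1)^2$ we get $\operatorname{Ent}F\le CM\operatorname{Var}\sqrt F$. On centred functions, the sum of the two conditional expectations has norm at most $1+\rho$. Hence
$$(1-\rho)\operatorname{Var}\sqrt F\le\operatorname{Var}(\sqrt F\mid\sigma)+\operatorname{Var}(\sqrt F\mid\omega)\le I(F),$$
where the last step applies $\operatorname{Var}\sqrt F\le\operatorname{Ent}F$ conditionally. ∎

The next lemma removes a small defect $\eta$ with almost no loss in $\delta$.

**Lemma 2.2.** *There is an absolute constant $C_0$ with the following property. If $0<\epsilon\le1/2$ and $0<\eta\le(\epsilon\delta/M)^{C_0/\epsilon}$, then $\mathrm{SE}(\delta,\eta)$ implies $\mathrm{SE}((1-\epsilon)\delta,0)$.*

*Proof.* Put $a=1-\delta$ and $p=1+a$. Applying Lemma 2.1 to $|f|^{u/p}$ and using Jensen's inequality gives
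$$\|Tf\|_{u/a}\le e^\eta\|f\|_u\qquad(u\ge p).\tag{2.1}$$
The same holds for $T^*$.

We first show that $\rho\le a+\epsilon\delta/2$. Suppose $\rho>a$, and take centred unit vectors $f,g$ with $Tf=\rho g$ and $T^*g=\rho f$. Iterating (2.1) $O(1/\delta)$ times from $u=2$ gives $\|f\|_3,\|g\|_3\le C$. Since
$$|1+x|^p\le1+px+\tfrac12pax^2+C|x|^3,$$
testing Lemma 2.1(1) on $1+zf$ and $1+zg$ gives $1+\rho z^2\le e^\eta(1+az^2+Cz^3)$ for $0<z\le1$. Taking $z=\eta^{1/3}$ proves the claim.

Now put $\tilde a=a+\epsilon\delta$ and $\tilde p=1+\tilde a$. Let $f,g\ge0$ maximize $\mathbb E[fg]$ subject to $\|f\|_{\tilde p}=\|g\|_{\tilde p}=1$. Call the maximum $\Theta\ge1$. We must show that $\Theta=1$. Equality in Hölder's inequality gives
$$Tf=\Theta g^{\tilde a},\qquad T^*g=\Theta f^{\tilde a}.$$
By (2.1), the quantity $y(u)=\log\max(\|f\|_u,\|g\|_u)$ satisfies
$$y(\tilde p)=0,\qquad y(u\tilde a/a)\le(y(u)+\eta)/\tilde a.$$
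Set $\xi=\epsilon\delta/20$ and iterate $k=\lceil2(\epsilon\delta)^{-1}\log(M/\xi)\rceil$ times. We reach an exponent $u\ge M/\xi$ with $y(u)\le k\eta e^{2\delta k}\le\xi$, provided $C_0$ is large. Hence $y(\infty)\le y(u)+M/u\le2\xi$.

It follows that $g=(Tf/\Theta)^{1/\tilde a}$ is an $(e^{2\xi}/\tilde a)$-Lipschitz function of $Tf$. Therefore
$$\operatorname{Var}g\le(e^{2\xi}\rho/\tilde a)^2\operatorname{Var}f,$$
and the same holds with $f,g$ exchanged. But $e^{2\xi}\rho/\tilde a\le e^{2\xi}(1-\epsilon\delta/2)<1$. So $f$ and $g$ are constant, and $\Theta=1$. ∎

## 3. Equilibrium estimates

The hypothesis $\beta<\beta_c$ enters only through the theorem of Duminil-Copin, Raoufi and Tassion [DRT, Theorem 1.2]: under the wired random-cluster measure on a ball of radius $r$, the centre is connected to the boundary with probability at most $e^{-cr}$. By monotonicity in the domain, this also holds for boxes.

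Given $\mathcal F_{B_r(v)^{\mathsf c}}$, the edges touching $B_r(v)$ follow the wired measure conditioned on a decreasing event. The FKG inequality therefore gives, for every subgraph $G$,
$$\nu_G\big(v\leftrightarrow B_r(v)^{\mathsf c}\mid\mathcal F_{B_r(v)^{\mathsf c}}\big)\le Ce^{-cr}.\tag{3.1}$$

Let $e$ be an edge of $G$ at $v$. Let $\phi^1_r$ and $\phi^0_r$ be the edge marginal of $\nu_G$ conditioned on all edges not touching $B_r(v)$ being open and closed, respectively. In the standard monotone coupling, they disagree only on open edges of the upper configuration connected to the boundary. Hence
$$0\le\phi^1_r(e\text{ open})-\phi^0_r(e\text{ open})\le Ce^{-cr}.\tag{3.2}$$

The next lemma is a form of ratio weak mixing; compare [A].

**Lemma 3.1.**

1. *If $e$ is an edge of $G$ at $v$ and $\mathcal A\in\mathcal F_{B_r(v)^{\mathsf c}}$, then $\nu_{G-e}(\mathcal A)=\nu_G(\mathcal A)\exp(O(e^{-cr}))$.*
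2. *If $\operatorname{dist}(A,B)\ge r\ge10$, $\mathcal A\in\mathcal F_A$ and $\mathcal B\in\mathcal F_B$, then*
$$\nu_G(\mathcal A\cap\mathcal B)=\nu_G(\mathcal A)\nu_G(\mathcal B)\exp(O(|A|e^{-cr})).$$

*Proof.* Condition on $\mathcal F_{B_r(v)^{\mathsf c}}$ and reveal the clusters meeting $B_r(v)^{\mathsf c}$. By (3.1), they avoid $B_{r/2}(v)$ with conditional probability $1-O(e^{-cr})$. By monotonicity and (3.2),
$$\nu_G(e\text{ closed}\mid\mathcal A)=\nu_G(e\text{ closed})+O(e^{-cr}).$$
Both probabilities are at least $e^{-\beta}$, and $\nu_{G-e}=\nu_G(\cdot\mid e\text{ closed})$. Bayes' formula gives part 1.

For part 2, delete one at a time the $O(|A|r^d)$ edges leaving $A^{+\lfloor r/2\rfloor}$. This makes $\mathcal A$ and $\mathcal B$ independent. Apply part 1 to $\mathcal A$, $\mathcal B$ and $\mathcal A\cap\mathcal B$ at each deletion. ∎

**Lemma 3.2.** *For nonempty $W$, the measure $\nu_W$ satisfies $\mathrm{SE}(c|W|^{-2},0)$.*

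*Proof.* We first show that rate-one heat-bath dynamics for the edge marginal has spectral gap at least $c$, uniformly in $W$. The argument is that of Martinelli and Olivieri [MO].

Use the monotone coupling. Let $a(t)$ be the supremum, over $n,W,e$, of the probability that the top and bottom chains disagree at $e$ at time $t$. Compare them with the two chains on edges touching $B_r(v)$ whose other edges are frozen open and closed. For fixed $r$, these converge uniformly to $\phi_r^1$ and $\phi_r^0$. Thus (3.2) gives $a(t)\to0$. Moreover,
$$a(2t)\le Cr^da(t)^2+Ce^{-cr}.$$
Indeed, the Markov property gives the first term when there is a disagreement in this box at time $t$. Otherwise both chains agree there with a stationary copy. They are then sandwiched between the two frozen-boundary chains started from that copy. The laws of those chains stay between $\phi_r^0$ and $\phi_r^1$, so (3.2) gives the second term.

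Put $y(t)=-\log a(t)$ and take $r\asymp y(t)$. For large $t$ we get $y(2t)\ge2y(t)-C\log y(t)$. Hence $y(2^kt_1)\ge c2^k$ for a large constant $t_1$, which gives the uniform gap.

Now let $g=Tf$. If $e=uv$ is closed in $\omega$, then $g(\omega\cup e)=\mathbb E[f\mid\omega,\sigma_u=\sigma_v]$. The added conditioning has probability at least $1/q$, so $(g(\omega\cup e)-g(\omega))^2$ is at most $q$ times the conditional variance of $f$ given $\omega$. The gap gives
$$\operatorname{Var}g\le C|W|(\operatorname{Var}f-\operatorname{Var}g).$$
Thus $1-\rho\ge c/|W|$, and Lemma 2.1(3) applies. ∎

**Coarse graining.** Partition $\mathbb T$ into a product grid of *cells* with sides in $[b,2b]$. Two cells are adjacent if they are at distance one. Choose $\kappa=\kappa(d)$ such that, for each cell $Q$ and each $k\ge0$,
$$\sum_{\Gamma\ni Q\text{ connected},\ |\Gamma|\ge k}e^{-\kappa|\Gamma|}\le e^{-k}.\tag{3.3}$$
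Split the cells into $J=J(d)$ classes so that, within a class, the sets $Q^{+b}$ are at mutual distance at least two. Let $\mathcal H_a=\mathcal F_{U_a^{\mathsf c}}$, where $U_a$ is the union of these sets in class $a$.

Call $Q$ *bad* if some $v\in Q$ is connected to $B_b(v)^{\mathsf c}$. Given $\mathcal H_a$, the cells of class $a$ are bad independently. By (3.1), we can fix $b$ so large that each has conditional probability at most $e^{-2J(\kappa+2)}$ of being bad. In particular,
$$\nu_W(\text{all cells of }\Gamma\text{ are bad})\le e^{-2(\kappa+2)|\Gamma|}.\tag{3.4}$$

Let $V_{A,r}$ be the total number of vertices in clusters that meet $A$ and have diameter at least $r$. The second estimate below is related in spirit to the shattering–escape dichotomy of [BGPZ].

**Lemma 3.3.** *Under $\nu_W$, for $r>2b$ and every density $F$,*
$$\log\mathbb Ee^{cV_{A,r}}\le|A|e^{-cr},\qquad \mathbb E[FV_{A,r}]\le C\,I(F)+C|A|e^{-cr}.$$

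*Proof.* Let $\mathscr A$ be the family of sets of cells each of whose components meets $A$ and has at least $r/2b$ cells. By (3.3),
$$\sum_{\Gamma\in\mathscr A}e^{-\kappa|\Gamma|}\le\exp(|A|e^{-r/2b}).$$
The cells met by the clusters counted in $V_{A,r}$ are all bad. They form a set $\Gamma(\omega)\in\mathscr A$, and $V_{A,r}\le(2b)^d|\Gamma(\omega)|$. The first estimate now follows from (3.4).

Let $n_a(\Gamma)$ count the bad cells of class $a$ in $\Gamma$, and put
$$Y_a=\max_{\Gamma\in\mathscr A}\{J(\kappa+2)n_a(\Gamma)-(\kappa+1)|\Gamma|\}.$$
Then $\sum_aY_a\ge J|\Gamma(\omega)|$. Bounding the exponential of the maximum by a sum gives $\mathbb E[e^{Y_a}\mid\mathcal H_a]\le\exp(|A|e^{-r/2b})$. The entropy inequality therefore gives
$$\mathbb E[FY_a]\le\operatorname{Ent}(F\mid\mathcal H_a)+|A|e^{-r/2b}.$$

Given $\mathcal H_a$, the measure is a product of systems of finitely many types. Each has $\rho<1$, because the empty edge set is compatible with every spin configuration. Lemma 2.1(2,3) yields
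$$\operatorname{Ent}(F\mid\mathcal H_a)\le C\big(\operatorname{Ent}(F\mid\mathcal H_a,\sigma)+\operatorname{Ent}(F\mid\mathcal H_a,\omega)\big)\le C\,I(F).$$
Summing over $a$ completes the proof. ∎

## 4. Proof of Theorem B

Let $\delta(L)\le1/2$ be the largest constant such that $\mathrm{SE}(\delta(L),0)$ holds for all $\nu_W$ with $|W|\le L^d$, on all the tori considered. Lemma 3.2 gives $\delta(L)\ge cL^{-2d}$. We prove that, for large $L=\ell^4$,
$$\delta(L^2)\ge(1-C\ell^{-1/4})\delta(L).\tag{4.1}$$
The losses are summable under repeated squaring, so this proves the theorem. Averaging over cuts in a recursion on scales is a classical device; see [CP].

Fix $W$ with $|W|\le L^{2d}$. We may assume $n\ge L$, since otherwise $|W|\le L^d$.

**Step 1: small clusters.** Suppose the density $F$ is supported on configurations whose clusters all have diameter less than $\ell$. Put $H_j=\{v\in W:v_1\in Z_j\}$. The sets $H_j^{+\ell}$ are at mutual distance at least $\ell^2$. Subadditivity of Shannon entropy and Lemma 3.1 give
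$$\sum_{j\le s}\operatorname{Ent}\mathbb E[F\mid\mathcal F_{H_j^{+\ell}}]\le\operatorname{Ent}F+Ce^{-c\ell}.$$
Every atom of $\mathcal C_{H_j}$ charged by $F$ belongs to $\mathcal F_{H_j^{+\ell}}$. Hence, for some $j$,
$$\operatorname{Ent}(F\mid\mathcal C_{H_j})\ge(1-1/s)\operatorname{Ent}F-Ce^{-c\ell}.$$

Condition the measure $F\nu_W$ on $\mathcal C_{H_j}$. This gives a random density $F'$ with respect to some $\nu_{W'}$, where $W'\cap H_j=\varnothing$. It still has only small clusters. The average of $\operatorname{Ent}F'$ is $\operatorname{Ent}(F\mid\mathcal C_{H_j})$, and the average of $I(F')$ is at most $I(F)$.

Repeat this in the other coordinate directions. Each component of the final vertex set has at most $L^d$ vertices. Tensorization gives
$$(1-C\ell^{-2})\delta(L)\operatorname{Ent}F\le I(F)+Ce^{-c\ell}.\tag{4.2}$$

**Step 2: general densities.** Partition $\mathbb T$ into boxes with sides in $[\ell/2,\ell]$. In each cluster of diameter at least $\ell$, close the edges that join different boxes. Averaging over translates of the partition shows that, for each $\omega$, we can choose this edge set $D(\omega)$ with
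$$|D(\omega)|\le CV_{W,\ell}(\omega)/\ell.$$
Sample $(\sigma,\omega)$ from $F\nu_W$, and let $\widetilde F$ be the density of $(\sigma,\omega\setminus D)$. Step 1 applies to $\widetilde F$.

The operation leaves $\sigma$ unchanged. It changes the Shannon entropies of $(\sigma,\omega)$ and of $\omega$ by at most the Shannon entropy $H(D)$. It changes the logarithms of their equilibrium weights by $O(|D|)$.

Binary entropy satisfies $h(x)\le yx+e^{-y}$ for all $y>0$. Summing over edges gives $H(D)\le\sqrt\ell\,\mathbb E[F|D|]+d|W|e^{-\sqrt\ell}$. Now $I$ is twice the joint relative entropy minus the two marginal relative entropies. Lemma 3.3 therefore gives
$$|\operatorname{Ent}F-\operatorname{Ent}\widetilde F|+|I(F)-I(\widetilde F)|\le C\ell^{-1/2}I(F)+Ce^{-\sqrt\ell/2}.$$
Together with (4.2), this shows that $\nu_W$ satisfies
$$\mathrm{SE}\big((1-C\ell^{-1/2})\delta(L),\ Ce^{-\sqrt\ell/2}\big).$$

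Apply Lemma 2.2 with $\epsilon=\ell^{-1/4}$ and $M=CL^{2d}$. Since $\delta(L)\ge cL^{-2d}$, the permitted defect is at least $\exp(-C\ell^{1/4}\log\ell)$, which suffices. This proves (4.1). ∎

Fix $K\ge2$ as in Theorem B. We will use two consequences. By Lemma 2.1, there is a constant $p'>2$ such that
$$\|Tf\|_{p'}\le\|f\|_2,\tag{4.3}$$
and this also holds for independent copies of the system. Under every $\nu_W$, functions $g=g(\omega)$ satisfy
$$\operatorname{Ent}g\le K\operatorname{Ent}(g\mid\sigma)\quad(g\ge0),\qquad\operatorname{Var}g\le K\operatorname{Var}(g\mid\sigma).\tag{4.4}$$
The second inequality is the linearization of the first.

In particular, $\lambda_n\le1-1/K$. For an edge $uv$, the function $f=\mathbf 1\{\sigma_u=\sigma_v\}$ has $Tf=q^{-1}+(1-q^{-1})\mathbf 1\{u\leftrightarrow v\}$, whose variance is at least $c$. Thus
$$c\le\lambda_n\le1-c.\tag{4.5}$$

## 5. Local equilibrium from an arbitrary start

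Fix any initial state. Let $f_{t,A}$ be the density of the law of $X_t|_A$ with respect to the marginal of $\pi$.

**Lemma 5.1.** *For all $A$ and $t$, we have $\log\|f_{t,A}\|\le C|A|e^{-ct}$.*

*Proof.* Let $h\ge0$ be $A$-local, and let $r$ be a large integer. For $r<k\le2r$, put $\omega^k=\omega\cap E(A^{+k})$. Let $N_k$ count the vertices at distance exactly $k$ from $A$ that are joined to $A$ in $\omega^k$.

On the $\omega^k$-clusters meeting $A$, colouring according to $\omega$ amounts to colouring independently and conditioning on at most $N_k$ equalities. Hence $Th(\omega)\le q^{N_k}Th(\omega^k)$.

Given $\omega^k$, with probability at least $e^{-2d\beta N_k}$ all edges leaving $A^{+k}$ from these $N_k$ vertices are closed. In that case $Th(\omega)=Th(\omega^k)$. Combining the two observations gives
$$Th\le e^{CN_k}\,\mathbb E[Th\mid\omega^k].$$
Take the geometric mean over $k$ and use the AM–GM inequality:
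$$Th\le g:=\exp\Big(\frac Cr\sum_kN_k\Big)\cdot\frac1r\sum_k\mathbb E[Th\mid\omega^k].$$

Fix $u\in(2,p')$. Since $\sum_kN_k\le V_{A,r}$, Hölder's inequality, Lemma 3.3 and (4.3) give
$$\|g\|_u\le\exp(|A|e^{-cr})\|h\|$$
for all $r\ge r_0$, where $r_0$ is a constant. The function $T^*g$ is $A^{+2r}$-local. With $\theta=2/u<1$, we obtain
$$\mathbb E_xh(X_{t+1})\le\langle f_{t,A^{+2r}},T^*g\rangle\le\|f_{t,A^{+2r}}\|_{u/(u-1)}\|g\|_u\le\|f_{t,A^{+2r}}\|^\theta\|g\|_u.$$
The last step interpolates between $L^1$ and $L^2$. Taking the supremum over $h$ gives
$$\log\|f_{t+1,A}\|\le\theta\log\|f_{t,A^{+2r}}\|+|A|e^{-cr}.$$
Since $\log\|f_{0,A}\|\le C|A|$, iteration bounds $\log\|f_{t,A}\|$ by $C|A|(4rt+1)^d(\theta^t+e^{-cr})$. Take $r=r_0+t$. ∎

**Corollary 5.2.** *There is a constant $t_0$ such that, for every initial state, every $t\ge t_0$ and every $v$, the cluster of $v$ in $\omega_t$ has diameter at least $r$ with probability at most $Ce^{-cr}$.*

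*Proof.* The event that all cells of $\Gamma$ are bad depends on $E(A)$ for a set $A$ with $|A|\le C|\Gamma|$. For $t\ge t_0$, Lemma 5.1 gives $\|f_{t,A}\|\le e^{|\Gamma|}$. By Cauchy–Schwarz and (3.4), the event has probability at most $e^{-\kappa|\Gamma|}$ for $\omega_t$. Now sum using (3.3). ∎

We couple SW chains using shared edge marks and shared i.i.d. vertex colours, as in [NS]. Each cluster takes the colour of its first vertex in a fixed order. This coupling has the following locality property.

**(Loc)** Suppose two chains agree on $A^{+(\ell+1)}$ at time $t$. If, in one of them, every cluster of $\omega_t$ meeting $A$ has diameter at most $\ell$, then they agree on $A$ at time $t+1$. This remains true if one chain runs on an induced subgraph containing $A^{+(\ell+1)}$.

## 6. Erasing corridors

Let $\mathcal O(S,\ell)$ be the event that all clusters meeting $S$ lie in $S^{+\ell}$. It is determined by the edges in $E(S^{+(\ell+1)})$. It is also determined by the edges outside $E(S)$, since an escaping path can be started at its last vertex in $S$.

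The next lemma shows that, after one step, erasing a suitable system of corridors loses little information.

**Lemma 6.1.** *Let $S_1,\dots,S_s\subset\mathbb T$. Suppose $g=g(\omega)$ depends only on edges that lie in $E(S_j)$ for all but at most $d$ indices $j$. Put $U_j=S_j^{+(\ell+1)}$ and $\mathcal O_j=\mathcal O(S_j,\ell)$. Then*
$$\sum_j\operatorname{Var}(T^*g\mid\sigma_{U_j})\le dK\operatorname{Var}g+\sum_j\mathbb E[g^2\mathbf 1_{\mathcal O_j^{\mathsf c}}].$$
*If $g\ge0$, then also*
$$\sum_j\operatorname{Ent}(T^*g\mid\sigma_{U_j})\le dK\operatorname{Ent}g+Cn^d\sum_j\mathbb E[g\mathbf 1_{\mathcal O_j^{\mathsf c}}].$$

*Proof.* We prove the entropy statement first. Put $g_j=\mathbb E[g\mid\sigma,\omega_{E(S_j)^{\mathsf c}}]$. Given $\sigma$ the edges are independent, so Shearer's inequality gives
$$\sum_j\operatorname{Ent}(g_j\mid\sigma)\le d\operatorname{Ent}(g\mid\sigma)\le d\operatorname{Ent}g.\tag{6.1}$$

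The function $g_j$ depends on the spins only through $\sigma_{S_j}$. Given $\mathcal C_{S_j}$, it is therefore a function of the remaining edges alone. Applying (4.4) on the remaining graph gives
$$\operatorname{Ent}(g_j\mid\mathcal C_{S_j})\le K\operatorname{Ent}(g_j\mid\mathcal C_{S_j},\sigma)\le K\operatorname{Ent}(g_j\mid\sigma).\tag{6.2}$$

The event $\mathcal O_j$ belongs to both $\mathcal C_{S_j}$ and $\mathcal F_{U_j}$. On it, $\mathcal F_{U_j}$ refines $\mathcal C_{S_j}$. Off it, bound the entropy on each atom of $\mathcal F_{U_j}$ by $Cn^d$ times the conditional mean. Since $\mathcal O_j$ is determined by the edges outside $E(S_j)$, this gives
$$\operatorname{Ent}(g_j\mid\mathcal F_{U_j})\le\operatorname{Ent}(g_j\mid\mathcal C_{S_j})+Cn^d\,\mathbb E[g\mathbf 1_{\mathcal O_j^{\mathsf c}}].\tag{6.3}$$

Finally, conditioning on $\sigma$ maps $\mathcal F_{U_j}$-measurable functions to $U_j$-local ones. It therefore sends $g_j$ to $T^*g$, and $\mathbb E[g_j\mid\mathcal F_{U_j}]$ to $\Pi_{U_j}T^*g$. By data processing,
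$$\operatorname{Ent}(T^*g\mid\sigma_{U_j})\le\operatorname{Ent}(g_j\mid\mathcal F_{U_j}).\tag{6.4}$$
Combining (6.1)–(6.4) proves the claim.

The variance proof is the same. Inequality (6.1) follows from the orthogonal (Hoeffding) decomposition on a product space. The error in (6.3) becomes $\mathbb E[g_j^2\mathbf 1_{\mathcal O_j^{\mathsf c}}]\le\mathbb E[g^2\mathbf 1_{\mathcal O_j^{\mathsf c}}]$, and (6.4) is $L^2$ contraction. ∎

## 7. The top of the spectrum

In a product chain, modes involving two or more factors decay at the squared rate. We now prove an approximate version of this fact. For centred functions $f,w$, put
$$N(f,w)=\|f\|^2+\|w\|^2,\qquad\mathcal Q(f,w)=2\langle Pf,w\rangle-\lambda_n^2N(f,w).$$

**Lemma 7.1.** *Let $L=\ell^4\le n$ be large and $|A|\le L^{2d}$. Let $f,w$ be centred, with $f$ being $A$-local. There are sets $A_i$ and centred $A_i$-local functions $f_i$ with the following properties. Each $A_i$ lies in a box of side $L$, and the sets $A_i^{+\ell^2}$ are disjoint subsets of $A^{+L}$. With $w_i=\Pi_{A_i^{+\ell^2}}w$,*
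$$\sum_iN(f_i,w_i)\le(1+C\ell^{-1/4})N(f,w),\qquad\mathcal Q(f,w)\le\sum_i\mathcal Q(f_i,w_i)+C\ell^{-1/4}N(f,w).$$

*Proof.* Normalize $N(f,w)=1$. Call a quantity *negligible* if it is $O(e^{-c\ell})$. All localization sets below have size polynomial in $\ell$.

Let $h$ be $S$-local for such a set $S$, with $\|h\|\le1$. By (3.1), (4.3) and Hölder's inequality,
$$\|Th\,\mathbf 1_{\mathcal O(S,\ell)^{\mathsf c}}\|\text{ is negligible.}\tag{7.1}$$
The function $Th\,\mathbf 1_{\mathcal O(S,\ell)}$ depends only on $E(S^{+(\ell+1)})$. Hence
$$\|(1-\Pi_{S^{+(\ell+1)}})Ph\|\text{ is negligible.}\tag{7.2}$$

*Removing corridors.* Apply Lemma 6.1 to $g=Tf\,\mathbf 1_{\mathcal O(A,\ell)}$ and $S_j=A^{+(\ell+1)}\cap\Omega_j$. Its error term is negligible, again by (4.3). So for some $j$, the projections $\Pi_k:=\Pi_{S_j^{+k(\ell+1)}}$ satisfy
$$\|(1-\Pi_1)Pf\|\le C/\ell.$$
By orthogonality, some $k\in\{1,\dots,\ell\}$ has $\|(\Pi_{k+1}-\Pi_k)f\|^2\le1/\ell$. Put $f'=\Pi_kf$. Using $P^2\le P$ and (7.2), we get
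$$\|P(f-f')\|^2\le\langle f,(1-\Pi_k)Pf\rangle-\langle(\Pi_{k+1}-\Pi_k)f,Pf'\rangle+Ce^{-c\ell}\le C\ell^{-1/2}.$$

Let the $A_i$ be the $k(\ell+1)$-neighbourhoods of the nonempty intersections of $S_j$ with rooms. They have the required geometry. The sets $D_i=A_i^{+\ell^2}$ are at mutual distance at least $10\ell^2$. Put $w'=\Pi_{\bigcup_iD_i}w$. By (7.2), $\langle Pf',w-w'\rangle$ is negligible. Since $N(f',w')\le N(f,w)$,
$$\mathcal Q(f,w)\le\mathcal Q(f',w')+C\ell^{-1/4}.$$

*Comparison with a product.* Take an independent copy of $\nu$ for each $i$. Evaluate $f'$ and $w'$ by reading the spins of $D_i$ from the $i$-th copy.

On $\bigcap_i\mathcal O(D_i,\ell)$, the functions $Tf'$ and $Tw'$ are given by the same formulas in the original and product systems. These formulas involve only the edges inside the sets $D_i^{+(\ell+1)}$. By Lemma 3.1, the two laws on these sets have density ratio $1+O(e^{-c\ell})$. The complementary event contributes negligibly in both systems, as in (7.1). Thus $N(f',w')$ and $\langle Pf',w'\rangle=\mathbb E[Tf'\,Tw']$ change negligibly on passing to the product.

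In the product system, $\mathcal Q$ and $N$ split over the Hoeffding decomposition.

* The constant components are negligible, because $f'$ and $w'$ are centred in the original system.
* On components of order at least two, the product transition operator has norm at most $\lambda_n^2$. Their contribution to $\mathcal Q$ is nonpositive.
* The $i$-th first-order component of $w'$ differs negligibly from $\Pi_{D_i}w$, by the density comparison.

Let $f_i$ be the $i$-th first-order component of $f'$. It is centred and $A_i$-local, and both inequalities follow. ∎

Fix a large fourth power $R\le n$ and a centred function $u$. Iterate Lemma 7.1 down the scales $R^{2^k}$. Start with $A=\mathbb T$ and $f=w=u$, at the scale $L$ with $L\le n<L^2$.

The next scale after $\ell^4$ is $\ell^2$, so the sets on which $w$ is successively projected are nested. We obtain disjoint sets $D_\alpha$, each in a box of side $2R$, and centred $D_\alpha$-local functions $f_\alpha$. With $w_\alpha=\Pi_{D_\alpha}u$, they satisfy
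$$\begin{aligned}\mathcal Q(u,u)&\le\sum_\alpha\mathcal Q(f_\alpha,w_\alpha)+CR^{-1/16}\|u\|^2,\\ \sum_\alpha N(f_\alpha,w_\alpha)&\le(2+CR^{-1/16})\|u\|^2.\end{aligned}\tag{7.3}$$

**Proposition 7.2.** *We have $|\lambda_n-\lambda|\le Cn^{-c}$ and $0<\lambda<1$.*

*Proof.* Let $\lambda_n(R)$ be the supremum of $\operatorname{Var}(Tf)/\operatorname{Var}f$ over nonconstant $B_{2R}(0)$-local functions. Define $\lambda_\infty(R)$ in the same way on $\mathbb Z^d$. Local functions are dense in $L^2$, so $\lambda_\infty(R)\uparrow\lambda$.

Since $P\ge0$, we have $2\langle Pf_\alpha,w_\alpha\rangle\le\lambda_n(R)N(f_\alpha,w_\alpha)$. Apply (7.3) to a $\lambda_n$-eigenfunction to get
$$\lambda_n-\lambda_n^2\le(\lambda_n(R)-\lambda_n^2)_++CR^{-1/16}.$$
By (4.5), for large $R$ this implies
$$\lambda_n(R)\le\lambda_n\le\lambda_n(R)+CR^{-1/16}.\tag{7.4}$$

Delete the edges leaving $B_{n/4}(0)$ and use Lemma 3.1(1), both on the torus and on arbitrarily large free boxes. This shows that the torus and infinite-volume laws on $\mathcal F_{B_{n/8}(0)}$ are within $Ce^{-cn}$ in total variation.

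Let $R\le n/100$ and let $f$ be $B_{2R}(0)$-local. By (3.1), both $\operatorname{Var}f$ and $\operatorname{Var}Tf$ differ between the two systems by at most $Ce^{-cn}\|f\|_\infty^2$. For centred $f$, we also have $\|f\|_\infty^2\le e^{CR^d}\operatorname{Var}f$. Thus
$$|\lambda_n(R)-\lambda_\infty(R)|\le Ce^{CR^d-cn}.$$
By (7.4), $\lambda_n(R')\le\lambda_n(R)+CR^{-1/16}$ for every $R'$. Letting $n\to\infty$ and then $R'\to\infty$ gives $0\le\lambda-\lambda_\infty(R)\le CR^{-1/16}$. Now take $R\asymp n^{1/(2d)}$ in (7.4), and use (4.5). ∎

In particular, $\lambda_n^t\asymp\lambda^t$ for $t\le2t_*$. Fix $\lambda^2<z_0<z_1<\lambda$. Let $\mathscr H$ be the span of the centred eigenfunctions of $P$ with eigenvalue at least $z_0$.

**Proposition 7.3.** *There is a constant $R$ such that, with $\Lambda_v=B_{2R}(v)$,*
$$\|u\|^2\le C\sum_v\|\Pi_{\Lambda_v}u\|^2\qquad(u\in\mathscr H).$$

*Proof.* For large $n$, we have $\mathcal Q(u,u)\ge2(z_0-\lambda_n^2)\|u\|^2\ge c\|u\|^2$. On the other hand,
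$$\mathcal Q(f_\alpha,w_\alpha)\le2\lambda_n\|f_\alpha\|\|w_\alpha\|-\lambda_n^2\|f_\alpha\|^2\le\|w_\alpha\|^2.$$
The sets $D_\alpha$ are disjoint, and $D_\alpha\subset\Lambda_v$ for any $v\in D_\alpha$. Take $R$ large in (7.3). ∎

## 8. Pointwise bounds for slow modes

We use two classical approximation facts [DL].

* A polynomial of degree $m$ bounded by one on $[0,1]$ has coefficients whose absolute values sum to at most $e^{Cm}$.
* (Jackson's theorem.) The best uniform approximation of $\psi\in C^k[0,1]$ by polynomials of degree at most $m$ has error at most $C_k\|\psi\|_{C^k}m^{-k}$.

**Lemma 8.1.** *Let $m\ge2$, and let $h$ be $B_m(v)$-local with $\|h\|\le1$. Let $\mathsf p$ be a polynomial of degree at most $4m$, bounded by one on $[0,1]$. For every ball $B=B_r(v)$ with $r\ge10m^{d+2}$, there is a $B$-local function $\zeta$ such that*
$$|\mathsf p(P)h-\Pi_B\mathsf p(P)h|\le\zeta\ \text{ pointwise},\qquad\|\zeta\|\le Ce^{-m}.\tag{8.1}$$
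*For a suitable constant $C_1$ and $\tau_m=\lceil C_1\log m\rceil$, we also have*
$$\|P^{\tau_m}\mathsf p(P)h\|_\infty\le C.\tag{8.2}$$

*Proof.* Couple the chain started from $x$ with one started from $\pi(\cdot\mid\sigma_B=x_B)$. By (Loc), they agree on $B_m(v)$ up to time $4m$, unless the second chain has a cluster of diameter exceeding $m^{d+1}$ that meets $B_{10m^{d+2}}(v)$ during this period.

Let $\zeta_0(x_B)\in[0,1]$ be the probability of this exceptional event. Stationarity and (3.1) give $\mathbb E\zeta_0\le Ce^{-cm^{d+1}}$. Since $\|h\|_\infty\le e^{Cm^d}$, the coefficient bound gives (8.1) with $\zeta=e^{Cm^d}\zeta_0$.

For $r=10m^{d+2}$ and large $C_1$, Lemma 5.1 gives $\|f_{\tau_m,B}\|\le3$ from every initial state. Now (8.2) follows from (8.1), Cauchy–Schwarz and $\|\mathsf p(P)h\|\le1$. ∎

Fix a smooth function $\chi:[0,1]\to[0,1]$ that vanishes on $[0,z_0]$ and equals one on $[z_1,1]$. Put $\ell_n=\lceil\log^2n\rceil$.

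**Lemma 8.2.** *Let $\|h\|\le1$.*

1. *If $h$ is $\Lambda_v$-local, then $\psi=\chi(P)h$ satisfies $\|\psi\|_\infty\le C$. Moreover, for every $k$,*
$$\mathbb E_\mu|\psi-\Pi_{B_r(v)}\psi|\le C_kr^{-k}$$
*whenever the marginal of the law $\mu$ on $B_r(v)$ has a density of $L^2(\pi)$-norm at most $3$.*
2. *If $h$ is local in a set of diameter at most $\ell_n^4$, and $t_*/4\le t\le2t_*$, then*
$$\|P^t(1-\chi(P))h\|_\infty\le C\lambda^t.$$

*Proof.* Let $\mathsf p_m$ be a best approximation of degree at most $m$ to $\chi(z)z^{-\tau_m}$. The $C^k$-norm of this function is at most $C_k\tau_m^kz_0^{-\tau_m}\le C_k'm^{C}$, where the exponent $C$ does not depend on $k$. By Jackson's theorem, the approximation error is $O_k(m^{-k})$ for every $k$.

Put $\chi_m=z^{\tau_m}\mathsf p_m$. For large $m$, it has degree at most $2m$, and
$$\chi_{2m}-\chi_m=z^{\tau_m}\big(z^{\tau_{2m}-\tau_m}\mathsf p_{2m}-\mathsf p_m\big).$$
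The bracket has degree at most $4m$ and supremum $O_k(m^{-k})$. Summing (8.2) over the scales $2^jm$ shows that, for $B_m(v)$-local $h$,
$$\sup_{[0,1]}|\chi-\chi_m|+\|(\chi-\chi_m)(P)h\|_\infty\le C_km^{-k}.\tag{8.3}$$

For part 1, taking $m$ to be a large constant gives $\|\psi\|_\infty\le C$. For large $r$, apply (8.3) and then (8.1) to $\chi_m/2$, with $m=\lfloor(r/10)^{1/(d+2)}\rfloor$. This gives the second assertion, since $k$ is arbitrary.

For part 2, take $m=\lceil n^\alpha\rceil$. Choose $\alpha>0$ so small that $\tau_m\le t_*/4$ and $z_1^{-\tau_m}\le(\lambda/z_1)^{t_*/4}$. Then choose $k$ so large that the bound in (8.3) is at most $n^{-d}\le\lambda^t$.

The polynomial $z^{t-\tau_m}(1-\chi_m)$ has degree at most $4m$. Its supremum on $[0,1]$ is at most $z_1^{t-\tau_m}+\lambda^t\le2\lambda^t$. Apply (8.2) to it, and use (8.3) for the remainder. ∎

**Corollary 8.3.** *For every centred $G$ there are centred $\Lambda_v$-local functions $h_v$ such that*
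$$\chi(P)G=\sum_v\chi(P)h_v,\qquad\sum_v\|h_v\|^2\le C\|G\|^2.$$
*Consequently, $\|\chi(P)G\|_\infty\le Cn^{d/2}\|G\|$.*

*Proof.* By Proposition 7.3, the map $u\mapsto(\Pi_{\Lambda_v}u)_v$ is bounded below on $\mathscr H$. Its adjoint $(h_v)\mapsto\operatorname{proj}_{\mathscr H}\sum_vh_v$ therefore has a right inverse of norm at most $C$. On centred functions, $\chi(P)=\chi(P)\operatorname{proj}_{\mathscr H}$. This gives the representation. The last claim follows from Lemma 8.2(1) and Cauchy–Schwarz. ∎

## 9. Proof of Theorem A

Proposition 7.2 proves the spectral assertions. From now on, $\ell=\ell_n$.

Call a state $y$ *good* if, from $y$, the probability that some $\omega_t$ with $t\le2t_*$ has a cluster of diameter exceeding $\ell$ is at most $n^{-10d}$. Corollary 5.2 and Markov's inequality give
$$\mathbb P_x(X_{t_0}\text{ is not good})\le n^{-10d}\qquad\text{for every }x.\tag{9.1}$$

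We will use the following approximate independence.

**(Ind)** Let $y$ be good and $t\le2t_*$. If $A_1,\dots,A_k$ are at mutual distances exceeding $2\ell^2$, then under $\mathbb P_y$ the joint law of the $X_t|_{A_i}$ is within $(k+1)n^{-10d}$ in total variation of the product of its marginals.

To see this, run coupled chains on the disjoint graphs $A_i^{+\ell^2}$. They are independent. Since $2t_*(\ell+1)\le\ell^2$, (Loc) shows that they all agree with $X_t$ on the sets $A_i$, except with probability $n^{-10d}$.

### Upper bound

Start from a good state $y$. Let $H(t)$ be the relative entropy of the law of $X_t$ with respect to $\pi$. Fix $t\in[t_*/4,2t_*]$.

Apply Lemma 6.1 with $S_j=\Omega_j$, taking $g$ to be the density of $\omega_{t-1}$. Then $T^*g$ is the density of $X_t$, and $\operatorname{Ent}g\le H(t-1)$. For some $j$, the set $U=\Omega_j^{+(\ell+1)}$ satisfies
$$H(t)\le\operatorname{Ent}f_{t,U}+C\ell^{-2}H(t-1)+Cn^{-9d}.\tag{9.2}$$

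Write $U=\bigcup_iA_i$ as a union of enlarged rooms. Put $G_i=f_{t,A_i}-1$ and $\Sigma=\sum_i\|G_i\|^2$.

Two laws on a set of size $M$ at total variation distance $\epsilon$ have Shannon entropies differing by at most $\epsilon\log M+h(\epsilon)$, where $h$ is binary entropy. Apply this using (Ind), and use Lemma 3.1 to factor the marginal of $\pi$ on $U$. We obtain
$$\operatorname{Ent}f_{t,U}\le\sum_i\operatorname{Ent}f_{t,A_i}+n^{-7d}\le\Sigma+n^{-7d}.\tag{9.3}$$

Put $G=\sum_iG_i$. Then $\Sigma=P^tG(y)$, and Lemma 3.1 gives $\|G\|^2\le2\Sigma$. Corollary 8.3 and Lemma 8.2(2) yield
$$\Sigma\le\|\chi(P)P^tG\|_\infty+\sum_i\|P^t(1-\chi(P))G_i\|_\infty\le Cn^{d/2}\lambda^t\sqrt\Sigma.$$
Thus $\Sigma\le Cn^d\lambda^{2t}$. Since $n^d\lambda^{2t}\ge n^{-d}$, (9.2) and (9.3) become
$$H(t)\le Cn^d\lambda^{2t}+C\ell^{-2}H(t-1).$$

Here $C\ell^{-2}\to0$, and $H\le Cn^d$ at all times. Iterating from time $\lceil t_*/4\rceil$ gives
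$$H(t)\le Cn^d\lambda^{2t}\qquad(t_*/3\le t\le2t_*).$$
Use Pinsker's inequality, (9.1) and the Markov property at the constant time $t_0$. For $t_*/2\le t\le2t_*$, we conclude that
$$\mathsf d_n(t)\le Cn^{d/2}\lambda^t=C\lambda^{t-t_*}.$$

### Lower bound

We use an eigenfunction as a distinguishing statistic, as in Wilson's method [W].

**An eigenfunction made of bounded terms.** Choose a complex joint eigenfunction $F$ of $P$ and the translations, with $PF=\lambda_nF$ and $\|F\|^2=n^d$. Proposition 7.3 and translation symmetry give $\|\Pi_{\Lambda_v}F\|\ge c$ for every $v$.

Since $\chi(\lambda_n)=1$, Corollary 8.3 gives $F=\sum_v\chi(P)h_v$ with $\sum_v\|h_v\|^2\le Cn^d$. Average this representation over translations, weighted by the conjugate of the translation character of $F$. This lets us assume that $\|h_v\|\le C$ for every $v$.

Let $M$ be a large constant, to be fixed below. Choose at least $c(n/M)^d$ points $v_j$ at mutual distance at least $10M$. After discarding at most half of them, either the real or the imaginary part of $F$, denoted $\Phi$, satisfies $\|\Pi_{\Lambda_{v_j}}\Phi\|\ge c$ for all $j$. We have
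$$P\Phi=\lambda_n\Phi,\qquad\|\Phi\|^2\le n^d,\qquad\Phi=\sum_v\psi_v,$$
where the $\psi_v$ are centred and obey the bounds of Lemma 8.2(1). Write $\psi_v^r=\Pi_{B_r(v)}\psi_v$.

**The maximum of $\Phi$ is of order $n^d$.** Rescaling $\Pi_{\Lambda_{v_j}}\Phi$ gives centred $\Lambda_{v_j}$-local functions $g_j$ with
$$\|g_j\|_\infty\le\tfrac12,\qquad\langle g_j,\Phi\rangle\ge c.$$
Put $D_j=B_M(v_j)$ and define
$$1+\tilde g_j=\frac{1+g_j}{1+\Pi_{D_j^{\mathsf c}}g_j},\qquad\mu=\prod_j(1+\tilde g_j)\,\pi.$$
The function $\tilde g_j$ is $D_j^{+1}$-local, and $\Pi_{D_j^{\mathsf c}}\tilde g_j=0$. Lemma 3.1 gives $\|\tilde g_j-g_j\|_\infty\le Ce^{-cM}$.

Integrating out the boxes one at a time shows that $\mu$ is a probability measure. Each ball $B_M(v)$ meets at most one $D_j$. The marginal of $\mu$ on that ball is that of $(1+\tilde g_j)\pi$ if it meets $D_j$, and that of $\pi$ if it meets none. Lemma 8.2(1) therefore gives
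$$\begin{aligned}\mathbb E_\mu\Phi&=\sum_j\sum_{v\in B_{2M}(v_j)}\langle\tilde g_j,\psi_v^M\rangle+O(n^dM^{-d-1})\\&=\sum_j\sum_{v\in B_{2M}(v_j)}\langle g_j,\psi_v\rangle+O(n^dM^{-d-1}).\end{aligned}$$

If $r=\operatorname{dist}(v,v_j)>2M$, replace $\psi_v$ by $\psi_v^{r/2}$ and use Lemma 3.1. This gives $|\langle g_j,\psi_v\rangle|\le Cr^{-d-1}$. Each inner sum in the last line is therefore $\langle g_j,\Phi\rangle+O(1/M)$. Hence
$$\mathbb E_\mu\Phi\ge cn^dM^{-d}-Cn^dM^{-d-1},$$
with constants independent of $M$. Fixing $M$ large gives $\max\Phi\ge cn^d$.

Start the chain at a maximizer and run it for $t_0$ steps. The mean of $\Phi$ is then $\lambda_n^{t_0}\max\Phi$. Since $\|\Phi\|_\infty\le Cn^d$, (9.1) shows that some good state $y$ has $\Phi(y)\ge cn^d$. Thus
$$\mathbb E_y\Phi(X_t)\ge cn^d\lambda^t\qquad(t\le2t_*).\tag{9.4}$$

**The variance.** Let $t_*/2\le t\le2t_*$ and $r=\lceil n^\alpha\rceil$. For small $\alpha>0$, Lemma 5.1 gives $\|f_{t,A}-1\|\le r^{-d}$ whenever $|A|\le2(2r+1)^d$.

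By Lemma 8.2(1) with large $k$, replacing $\psi_v,\psi_w$ by $\psi_v^r,\psi_w^r$ changes their covariance by $O(n^{-d})$. This holds under both $\pi$ and $P^t(y,\cdot)$.

* If $\operatorname{dist}(v,w)>3r$, both covariances are $O(n^{-d})$, by Lemma 3.1 and (Ind).
* For each of the remaining $O(n^dr^d)$ pairs, the two covariances differ by $O(r^{-d})$.

Summing over pairs gives
$$\operatorname{Var}_y\Phi(X_t)\le\operatorname{Var}_\pi\Phi+Cn^d\le Cn^d.$$
Apply Chebyshev's inequality under both laws, with threshold equal to half the mean in (9.4). We obtain
$$\mathsf d_n(t)\ge1-\frac{C}{n^d\lambda^{2t}}=1-C\lambda^{2(t_*-t)}.$$
This completes the proof of Theorem A. ∎
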